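\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[The skeleton of a Serrin domain]{The convex skeleton of planar solutions to the overdetermined torsion problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^2$ be an unbounded domain, of arbitrary topology, where the overdetermined torsion problem is solvable. We show that the components of $\R^2\setminus\Omega$ lie in distinct members of a canonical family of convex cells, and that $\Omega$ stays within a universal distance of the skeleton left between the cells. If $\Omega$ has finite topology or is doubly periodic, the skeleton is a balanced network of straight edges with positive weights, and $\Omega$ retracts onto it. The cells exist for the equation $\Delta u+f(u)=0$ with any locally Lipschitz $f$. The proof rests on an inequality valid in all dimensions: every bounded flat cross-section of a solution is under tension.
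\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge2$, be a connected open set with nonempty boundary of class $C^2$. We consider solutions $u\in C^2(\overline\Omega)$ of the overdetermined problem
\begin{equation}\label{main}
\begin{cases}
\Delta u+f(u)=0,\quad u>0 &\mbox{in $\Omega$},\\
u=0,\quad |\nabla u|=c &\mbox{on $\partial\Omega$},
\end{cases}
\end{equation}
where $c>0$ and $f$ is locally Lipschitz on $[0,\infty)$. We extend $u$ by zero and set $F(t)=\int_0^tf$. The case $f\equiv1$ is the overdetermined torsion problem, and $\Omega$ is then called a \emph{Serrin domain}. Bounded solutions are balls \cite{serrin}, so \emph{we assume throughout that $\Omega$ is unbounded}.

\medskip

Nontrivial Serrin domains were obtained by bifurcation in \cite{FMW}. Pacella, Ruiz and Sicbaldi \cite{PRS} found them for the relative problem in a cylinder with a generic base. They also raised two general questions: which domains admit a solution, and how far the analogy with constant mean curvature (CMC) surfaces extends.

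In the plane the following is known. Traizet \cite{T} classified the finitely connected solutions for $f\equiv0$. Ros and Sicbaldi \cite{RS} described the solutions contained in a half-plane. For finite topology and finite inradius they also proved that each end stays near a line, that one end is impossible, and that two ends confine $\Omega$ to a strip. Cerezo, Fern\'andez and Mira \cite{CFM} built a global family of periodic Serrin bands, and Hauswirth and Mira \cite{HM} showed that it contains every Serrin band. The latter authors point to the general shape of Serrin domains of finite topology as a next problem. The aim of this paper is to describe the global shape of all planar Serrin domains, including those of infinite topology.

\medskip

To state the result we introduce the stress tensor
\[
S=\Big(\frac12|\nabla u|^2+\frac{c^2}{2}-F(u)\Big)\mathrm{Id}-\nabla u\otimes\nabla u\quad\mbox{in }\Omega,\qquad S=0\quad\mbox{in }\R^N\setminus\Omega .
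\]
The equation gives $\operatorname{div}S=0$ in $\Omega$, and the boundary conditions give $S\nu=0$ for the normal $\nu$ to $\partial\Omega$. Hence $\operatorname{div}S=0$ in the sense of distributions in $\R^N$. If $N=2$, the Poincar\'e lemma, applied twice, yields the \emph{Airy function} $W\in C^{1,1}_{loc}(\R^2)$, defined up to an affine function by
\begin{equation}\label{airy}
D^2W=(\operatorname{tr}S)\,\mathrm{Id}-S .
\end{equation}
Let $D_j$ be the connected components of $\R^2\setminus\Omega$. On $D_j$ the function $W$ coincides with an affine function $A_j$. We define the convex \emph{cells} and the \emph{skeleton} of $\Omega$ by
\[
C_j=\{x\in\R^2:\ A_j(x)\ge A_k(x)\mbox{ for all }k\},\qquad \Gamma=\R^2\setminus\bigcup_j\inter C_j .
\]
By a \emph{balanced network} we mean a locally finite graph with straight edges, possibly unbounded, and positive weights, such that at each vertex the weighted outgoing unit vectors add up to zero. Our main result is the following.

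\begin{theorem}\label{Tmain}
Let $\Omega\subset\R^2$ be an unbounded Serrin domain. Then:
\begin{enumerate}
\item each $D_j$ is contained in $C_j$ and meets no other cell;
\item $\Gamma\subset\overline\Omega$, and $\dist(x,\Gamma)\le10c$ for every $x\in\Omega$;
\item $C_j$ is bounded if and only if $D_j$ is bounded;
\item if $\partial\Omega$ has finitely many components, or if $u$ is doubly periodic, then $\Gamma$ is a connected balanced network contained in $\Omega$, and it is a deformation retract of $\Omega$. The edge between $C_j$ and $C_k$ has weight $|\nabla A_j-\nabla A_k|$.
\end{enumerate}
\end{theorem}

Thus a Serrin domain of finite topology is a thickening of a finite network of strings in equilibrium. Its holes correspond to the bounded faces and its ends to the half-lines, whose weighted directions add up to zero. Doubly periodic solutions arise by reflection from the relative problem in a rectangle.

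The existence of the cells does not depend on the equation at all.

\begin{theorem}\label{Tf}
Let $N=2$, and let $u$ solve \eqref{main} for any locally Lipschitz $f$. Then for every $j$
\begin{equation}\label{support}
W>A_j\quad\mbox{in }\R^2\setminus D_j .
\end{equation}
In particular (1) of Theorem \ref{Tmain} holds, and the convex hulls of the sets $D_j$ are pairwise disjoint. If moreover $\Omega$ has finite inradius $R$, and $u$ and $\nabla u$ are bounded, then (2), (3) and (4) hold, with $5R$ in place of $10c$.
\end{theorem}

The first part requires no hypothesis on the topology, the growth of $u$ or the sign of $f$. It says that each $A_j$ supports the graph of $W$, although $W$ is in general not convex. Indeed, by \eqref{airy}, convexity is equivalent to the Modica-type bound $\frac12|\nabla u|^2+F(u)\le c^2/2$; see \cite{RSW} for estimates of that kind. For torsion this bound already fails in the disc.

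We replace the pointwise bound by an integral one, which holds in every dimension. The \emph{tension} in the unit direction $e$ is
\[
\tau_e=Se\cdot e=\frac12|\nabla u|^2-(\partial_eu)^2+\frac{c^2}2-F(u).
\]

\begin{theorem}\label{Ttension}
Let $N\ge2$ and let $u$ solve \eqref{main}. Let $H$ be an open half-hyperplane with unit normal $e$, let $\rho$ be the distance to the edge of $H$, and let $D$ be a bounded component of $\Omega\cap H$. Then
\begin{equation}\label{tension}
\int_D\rho\,\tau_e\ \ge\ 0 .
\end{equation}
The inequality is strict unless $D$ cuts off a bounded piece of $\Omega$, that is, unless there is a bounded open set $P\subset\Omega$, on one side of the hyperplane, with $D\subset\partial P\subset D\cup\partial\Omega$.
\end{theorem}

Let $D$ be a bounded component of a full hyperplane section that does not cut off a bounded piece. Varying the edge of $H$, we see that the total tension $\int_D\tau_e$ is positive and that its point of application $\int_Dx\,\tau_e/\int_D\tau_e$ lies in the closed convex hull of $D$.

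\medskip

Let us compare these results with the CMC theory. Korevaar and Kusner \cite{KK}, building on \cite{KKS}, proved that a properly embedded CMC surface of finite topology stays near a union of segments and half-lines. In the opposite direction, Kapouleas \cite{Ka} constructed CMC surfaces from balanced graphs. Theorem \ref{Tmain} is a counterpart of the first result in which the network is canonical and exactly balanced. The mechanism is common to the two theories: our argument also gives the analogue of \eqref{tension} for embedded CMC hypersurfaces (Proposition \ref{cmc}).

We do not determine which networks occur, and we do not obtain a one-to-one correspondence with CMC surfaces. Outside the two cases in (4), we do not know whether the family of cells is locally finite. The constant $10$ is not claimed to be sharp.

\medskip

The idea of the proof is to rotate $H$ about its edge in both directions and to record the minimum of $u$ along the arcs swept out. This running minimum is a supersolution, monotone in the angle, and so its Hamiltonian is monotone as well. The construction is inspired by the reflection method \cite{serrin} and by continuous Steiner symmetrization \cite{Br}.

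Several other ingredients are borrowed. The flux of $S$ is used for Serrin bands in \cite{HM}, and Airy potentials appear in related planar problems in \cite{Sm,LY}. The link between convex piecewise affine functions and networks under tension goes back to Maxwell; see \cite{BMMS}. The definition of $\Gamma$ imitates that of the spine of an amoeba \cite{PR}. The regularization in Section \ref{s2} is of the type studied in \cite{BCN}.

\medskip

Section \ref{s2} deals with supersolutions and their running minimum. In Section \ref{s3} we prove Theorem \ref{Ttension}, and in Section \ref{s4} we deduce \eqref{support}. Section \ref{s5} studies the skeleton and completes the proofs of Theorems \ref{Tf} and \ref{Tmain}.

\section{Supersolutions and their running minimum}\label{s2}

In this section $f$ is only assumed to be continuous. Put $V(t)=c^2/2-F(t)$ for $t>0$, put $V(0)=0$, and let
\[
J(w)=\int\Big(\frac12|\nabla w|^2+V(w)\Big).
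\]
Let $O$ be an open subset of $\R^N$ or of a flat manifold. A bounded, locally Lipschitz function $w\ge0$ on $O$ with bounded gradient is a \emph{supersolution} if
\begin{gather}
-\Delta w\ge f(w)\quad\mbox{weakly in }\{w>0\},\label{super1}\\
\mbox{for each $\kappa>c$ there is $\delta>0$ with $|\nabla w|\le\kappa$ a.e. in $\{w<\delta\}$.}\label{super2}
\end{gather}
A solution of \eqref{main} is a supersolution in every bounded open set.

We will use two operations. First, a supersolution remains one if it is set equal to zero on some components of $\{w>0\}$. Second, the infimum of a family of supersolutions with a common gradient bound and a common $\delta(\kappa)$ is a supersolution. For two functions this is Kato's inequality. The general case follows by a locally uniform limit of finite minima.

To remove the free boundary, fix $\kappa$ and $\delta$ as in \eqref{super2}. Take a convex $\Phi\in C^2([0,\infty))$ with $\Phi(0)=\Phi'(0)=\Phi''(0)=0$, $\Phi'>0$ in $(0,\infty)$ and $\Phi'=1$ in $[\delta,\infty)$. Define a continuous function $g$ and its primitive $G$ by
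\[
g(\Phi(t))=\kappa^2\Phi''(t)-\Phi'(t)f(t),\qquad G(\Phi(t))=\frac{\kappa^2}2\Phi'(t)^2-\int_0^t(\Phi')^2f ,
\]
and set $I(v)=\int(\frac12|\nabla v|^2+G(v))$. As $\kappa\to c$ and $\delta\to0$,
\begin{equation}\label{limit}
\nabla\Phi(w)\to\nabla w,\qquad G(\Phi(w))\to V(w)\qquad\mbox{boundedly and a.e.}
\end{equation}

\begin{lemma}\label{Lconvex}
Let $w$ be a supersolution and $v=\Phi(w)$. Let $\varphi\ge0$ be bounded, with bounded gradient and support of finite measure, and assume that $\{\varphi\ge t\}$ is compact in $O$ for all $t>0$. Then, integrating over the support of $\varphi$,
\[
I(v+\varphi)-I(v)\ge-\omega(\|\varphi\|_\infty)\int\varphi ,
\]
where $\omega$ is a modulus of continuity of $g$ on a bounded interval containing the values of $v$ and $v+\varphi$.
\end{lemma}

\begin{proof}
Test \eqref{super1} with $(\varphi\,\Phi'(w)-t)_+$ and let $t\to0$. Since $\Phi''(w)|\nabla w|^2\le\kappa^2\Phi''(w)$, we obtain $\int(\nabla v\cdot\nabla\varphi+g(v)\varphi)\ge0$. Therefore
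\[
I(v+\varphi)-I(v)\ge\int\big(G(v+\varphi)-G(v)-g(v)\varphi\big),
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{Lenergy}
If $w$ is a supersolution in $\R^N$ with compact support, then $J(w)\ge0$.
\end{lemma}

\begin{proof}
Let $v=\Phi(w)$, with Lipschitz constant $L$. For $\e>0$ define
\[
v_k(x)=\min_{0\le i\le k}v(x+i\e e_1).
\]
Each $v_k$ is the image under $\Phi$ of a supersolution with the same $\kappa$ and $\delta$. Moreover $0\le v_{k-1}-v_k\le L\e$, and $v_k\equiv0$ for $k$ large. By Lemma \ref{Lconvex},
\[
I(v_{k-1})-I(v_k)\ge-\omega(L\e)\int(v_{k-1}-v_k).
\]
Summing over $k$ gives $I(v)\ge-\omega(L\e)\int v$. Now let $\e\to0$ and use \eqref{limit}.
\end{proof}

Let $H=\{x_{N-1}>0,\ x_N=0\}$, with points $y=(z,\rho)\in\R^{N-2}\times(0,\infty)$. We endow $Y=H\times\R$ with the flat metric $|dy|^2+\rho^2d\theta^2$. The map $(y,\theta)\mapsto(z,\rho\cos\theta,\rho\sin\theta)$ is a locally isometric covering of the complement of the edge of $H$, which we call the axis. Functions on $\R^N$ are lifted to $Y$ without change of notation. The \emph{running minimum} of a function $w$ on $Y$ is
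\[
\underline w(y,\theta)=\min_{|s|\le\theta}w(y,s),\qquad\theta\ge0 .
\]

\begin{proposition}\label{Prun}
Let $w\ge0$ be bounded and locally Lipschitz on $Y\cap\{|y|<M\}$, with bounded gradient, and assume \eqref{super2}. Let $D$ be a component of $\{y:w(y,0)>0\}$ with $\overline D\subset\{|y|<M\}$. Suppose that:
\begin{enumerate}
\item[(a)] \eqref{super1} holds outside a compact set $K\subset\{\theta>0\}$, possibly empty, on which $w>\underline w$;
\item[(b)] $\underline w$ is independent of $\theta$ for $\theta$ large;
\item[(c)] on each ball compactly contained in $D$, the Lipschitz constant of $w(\cdot,\theta)-w(\cdot,0)$ tends to $0$ as $\theta\to0$, and for each $y\in D$ there exists
\[
\sigma(y)=\lim_{\theta\downarrow0}\frac{w(y,0)-\underline w(y,\theta)}{\rho\,\theta}.
\]
\end{enumerate}
Then, at $\theta=0$,
\begin{equation}\label{runineq}
\int_D\Big(\frac12|\nabla_yw|^2+V(w)-\frac12\sigma^2\Big)\rho\,dy\ge0 .
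\end{equation}
\end{proposition}

\begin{proof}
Let $m=\underline w$ for $y\in D$ and $m=0$ for $y\notin D$. Since $\underline w\le w(\cdot,0)=0$ on $H\cap\partial D$, the function $m$ is locally Lipschitz. It is nonincreasing in $\theta$.

\smallskip
\emph{Step 1: $m$ is a supersolution in $\{\theta>0\}$.} For $T/2<\theta<T$ we have
\[
\underline w(y,\theta)=\min_{0\le h\le T}\min\{w(y,\theta-h),\,w(y,h-\theta)\}.
\]
So $\underline w$ is locally the minimum of a compact family of isometric copies of $w$. This gives the gradient bound and \eqref{super2}.

Fix $(y_0,\theta_0)$ with $m(y_0,\theta_0)>0$. If $(y_0,s)\in K$ and $s\le\theta_0$, then $w(y_0,s)>\underline w(y_0,s)\ge\underline w(y_0,\theta_0)$. Hence the minimum at $(y_0,\theta_0)$ is attained only outside $K$. Near $(y_0,\theta_0)$ we may therefore discard, by compactness, all copies whose argument comes close to $K$. The remaining ones satisfy \eqref{super1}, and so does their minimum.

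\smallskip
\emph{Step 2: the Hamiltonian is monotone.} Define
\[
E(\theta)=\int_H\Big(\frac12|\nabla_ym|^2+V(m)-\frac{m_\theta^2}{2\rho^2}\Big)\rho\,dy .
\]
Let $E_\Phi$ be the same expression with $v=\Phi(m)$ and $G$ in place of $m$ and $V$. For $0\le\eta\in C_c^\infty((0,\infty))$ and small $\e>0$, put $v_\e(y,\theta)=v(y,\theta-\e\eta(\theta))$. By monotonicity, $0\le v_\e-v\le C\e\rho$. Lemma \ref{Lconvex} then gives $I(v_\e)-I(v)\ge-o(\e)$, where we integrate over a bounded range of $\theta$ containing the support of $\eta$. On the other hand, the change of variable $s=\theta-\e\eta(\theta)$ shows that
\[
I(v_\e)-I(v)=\e\int_0^\infty\eta'(s)E_\Phi(s)\,ds+O(\e^2).
\]
Thus $\int\eta'E_\Phi\ge0$. By \eqref{limit}, $\int\eta'E\ge0$, so $E$ agrees a.e. with a nonincreasing function.

\smallskip
\emph{Step 3: $E\ge0$.} For large $\theta$ we have $m(y,\theta)=m_\infty(y)$. We regard $m_\infty$ as a rotationally invariant function in $\R^N$. It is Lipschitz, has compact support, and is a supersolution away from the axis. The axis has codimension two and $\nabla m_\infty$ is bounded, so a cut-off argument shows that \eqref{super1} holds across it. By Lemma \ref{Lenergy}, $E(\theta)=J(m_\infty)/2\pi\ge0$ for large $\theta$. By Step 2, $E\ge0$ a.e. in $(0,\infty)$.

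\smallskip
\emph{Step 4: the limit $\theta\to0$.} We average $E$ over $(0,h)$ and let $h\to0$. By (c), the local Lipschitz constants of $m(\cdot,\theta)-w(\cdot,0)$ in $D$ tend to zero. By dominated convergence, the first two terms of $E$ converge to those of \eqref{runineq}. For the third, Jensen's inequality gives
\[
\frac1h\int_0^h\frac{m_\theta^2}{\rho^2}\,d\theta\ge\Big(\frac{m(y,0)-m(y,h)}{\rho h}\Big)^2\longrightarrow\sigma(y)^2 .
\]
Fatou's lemma yields \eqref{runineq}.
\end{proof}

\section{The tension of a cross-section}\label{s3}

We return to a solution of \eqref{main}, with $H$ as above, $e=e_N$, and $D$ a bounded component of $\Omega\cap H$. On $H$ we write $u_e=\partial_eu=\rho^{-1}u_\theta$. Proposition \ref{Prun} applies to $w=u$, with $K=\emptyset$ and $\sigma=|u_e|$, and gives exactly \eqref{tension}. To get strict inequality we push $u$ down on one side of $H$.

Let $B\subset\{\theta>0\}$ be a smooth domain whose closure is a compact subset of $\{u>0\}\subset Y$. Let $K\subset B$ be compact, and let $L$ be a Lipschitz constant for $f$ on $[0,\max_{\overline B}u]$. We say that $\psi\in C^\infty(\overline B)$ is \emph{admissible} if
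\[
\begin{cases}
0\le\psi<u\ \mbox{ in }\overline B,\qquad \psi=0\ \mbox{ on }\partial B,\\
\Delta\psi\ge L\psi\ \mbox{ in }B\setminus K,\qquad u-\psi>\underline u\ \mbox{ on }K .
\end{cases}
\]
We extend $\psi$ by zero. We denote by $\psi_e\ge0$ its normal derivative on $H$, taken from the side $\theta>0$.

\begin{proposition}\label{Pgap}
If $\psi$ is admissible, then
\[
\int_D\rho\,\tau_e\ge\int_D\rho\,q,\qquad\mbox{where }\ q=\frac12\Big(\max\{u_e,\psi_e-u_e\}^2-u_e^2\Big)\ge0 .
\]
\end{proposition}

\begin{proof}
We apply Proposition \ref{Prun} to $w=u-\psi$. In $B\setminus K$,
\[
-\Delta w-f(w)=\Delta\psi+f(u)-f(u-\psi)\ge\Delta\psi-L\psi\ge0 .
\]
The singular part of $\Delta\psi$ on $\partial B$ is nonnegative, because $\psi\ge0$. On $K$ we have $w>\underline u\ge\underline w$. This proves (a). Condition \eqref{super2} holds because $w$ is bounded away from zero on $\overline B$. Condition (b) holds because $w$ is $2\pi$-periodic in $\theta$ for large $|\theta|$.

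At points of $\partial B\cap\{\theta=0\}$ the boundary of $B$ is tangent to $\{\theta=0\}$, so $\nabla_y\psi=0$ there. Hence $\nabla_y\psi\to0$ uniformly as $\theta\to0$, and (c) holds with $\sigma=\max\{u_e,\psi_e-u_e\}\ge|u_e|$. Since $\tau_e=\frac12|\nabla_yu|^2+V(u)-\frac12u_e^2$, the claim follows from \eqref{runineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ttension}]
Only the case of equality remains. Fix $y_0\in D$. After a reflection we may assume $u_e(y_0)\le0$. Let $\Omega^+$ be the component of $\{u>0,\ \theta>0\}\subset Y$ adjacent to $D$.

Suppose that $u>\underline u$ somewhere in $\Omega^+$, and hence on a closed ball $K\subset\Omega^+$. Choose a connected $B$ as above, with $K\subset B\subset\Omega^+$, which coincides with $\{\theta>0\}$ near $y_0$. Take a smooth $\chi\ge0$, $\chi\not\equiv0$, supported in $K$, and solve
\begin{equation}\label{psi}
-\Delta\psi+L\psi=\e\chi\ \mbox{ in }B,\qquad\psi=0\ \mbox{ on }\partial B .
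\end{equation}
For small $\e>0$ the function $\psi$ is admissible. By Hopf's lemma $\psi_e(y_0)>0$, so $q>0$ near $y_0$. By Proposition \ref{Pgap}, the inequality \eqref{tension} is strict.

Equality therefore forces $u\equiv\underline u$ in $\Omega^+$. If $(y,\theta)\in\Omega^+$, then $u(y,s)\ge u(y,\theta)>0$ for $0\le s\le\theta$. So the projection of $\Omega^+$ to $H$ is a connected subset of $\Omega\cap H$ containing $D$, and it equals $D$. Consequently
\begin{equation}\label{subgraph}
\Omega^+=\{(y,\theta):\ y\in D,\ 0<\theta<\Theta(y)\},
\end{equation}
with $\Theta:D\to(0,\infty]$ lower semicontinuous, and $u_\theta\le0$ in $\Omega^+$.

We claim that $\Theta\le\pi$. The function $\underline u$ is independent of $\theta$ for $\theta\ge\pi$, so otherwise $u_\theta$ vanishes on an open subset of $\Omega^+$. Now $u_\theta\in W^{2,p}_{loc}$ solves a linear equation $\Delta u_\theta+a\,u_\theta=0$ with $a$ locally bounded. By the strong maximum principle $u_\theta\equiv0$ in $\Omega^+$. Then $\Theta\equiv\infty$, and $u$ vanishes on the boundary of the solid of revolution generated by $D$, except possibly on the axis. Since $\Omega$ minus the axis is connected, it coincides with that solid. This contradicts the unboundedness of $\Omega$.

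Hence $\Theta\le\pi$. In particular no point of $\overline D$ on the axis belongs to $\Omega$, since $\Theta=\infty$ near such a point. The image $P$ of $\Omega^+$ in $\R^N$ has the required properties.
\end{proof}

The same computation applies to CMC hypersurfaces. The next result is not needed later.

\begin{proposition}\label{cmc}
Let $U\subset\R^N$ be an open set with smooth boundary, whose principal curvatures with respect to the inner normal add up to a constant $h>0$. Let $D$ be a component of $U\cap H$ with compact closure in $H$, and assume that $H$ is transversal to $\partial U$ along $\partial D$. Then
\[
\int_{\partial D}\rho\,\sqrt{1-(\nu\cdot e)^2}\ \ge\ h\int_D\rho .
\]
\end{proposition}

\begin{proof}
We work in a large ball. Let $d=\dist(\cdot,\R^N\setminus U)$. For small $\delta$, the function $d$ is smooth in $\{0<d\le\delta\}$ and satisfies $\Delta d\le-h$ there. Put $\phi(t)=\int_0^t(1-s/\delta)_+^2\,ds$. Define a continuous $f$ by $f(\phi(t))=h\phi'(t)-\phi''(t)$ for $0\le t\le\delta$, and $f=0$ beyond $\phi(\delta)$.

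Then $w=\phi(d)$ is a supersolution with $c=1$, of class $C^2$ in $U$, and $V(w)=\frac12\phi'(d)^2-h\int_0^d(\phi')^2$ in $U$. Proposition \ref{Prun} gives
\[
\int_D\rho\Big(\phi'(d)^2\big(1-(\partial_ed)^2\big)-h\int_0^d(\phi')^2\Big)\ge0 .
\]
We divide by $\int_0^\delta(\phi')^2$ and let $\delta\to0$, using the coarea formula in $D$ for the first term.
\end{proof}

\section{The supporting planes of the Airy function}\label{s4}

From now on $N=2$. The sets $D_j$ are closed and form a locally finite family. Since $\Omega$ is connected, each $D_j$ is bounded by a single curve, which is either closed or a properly embedded line.

We need an elementary fact. Let $\Theta:[a,b]\to[0,\infty]$ be lower semicontinuous, with upper semicontinuous envelope $\Theta^*$. Then
\begin{equation}\label{Z}
Z=\{(r,t):\ a\le r\le b,\ \Theta(r)\le t\le\Theta^*(r)\}
\end{equation}
is connected. Indeed, it is compact in $[a,b]\times[0,\infty]$ and its fibres over $[a,b]$ are nonempty intervals. The points of $Z$ with $0<t<\infty$ lie on the boundary of the subgraph of $\Theta$.

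\begin{lemma}\label{Lchord}
If equality holds in \eqref{tension} for an interval $D$, then both endpoints of $D$ belong to the same set $D_k$.
\end{lemma}

\begin{proof}
Write $D=\{a<\rho<b\}$ with $a\ge0$. By the proof of Theorem \ref{Ttension}, the endpoints lie on $\partial\Omega$, and \eqref{subgraph} holds with $\Theta\le\pi$. Set $\Theta(a)=\Theta(b)=0$. Since $\Omega^+$ is a component of $\{u>0,\ \theta>0\}$, the function $u$ vanishes on $Z$. The image of $Z$ in the plane is thus a connected subset of $\R^2\setminus\Omega$ containing both endpoints.
\end{proof}

\begin{proof}[Proof of \eqref{support}]
Let $x\notin D_j$ and $b\in D_j$. Let $H$ be the open half-line from $x$ through $b$, with normal $e$, and let $\rho$ be the distance to $x$. By \eqref{airy}, the second derivative of $W$ along $H$ equals $\tau_e$ on $\Omega\cap H$. It vanishes a.e. on $H\setminus\Omega$, since $\nabla W$ is constant on each $D_k$. The function $A_j$ is the first order Taylor polynomial of $W$ at $b$, so Taylor's formula gives
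\begin{equation}\label{taylor}
W(x)-A_j(x)=\sum_D\int_D\rho\,\tau_e .
\end{equation}
The sum runs over the components $D$ of $\Omega\cap H$ lying between $x$ and $b$. By Theorem \ref{Ttension} every term is nonnegative.

Suppose that all the terms vanish. By Lemma \ref{Lchord}, each $D$ has both endpoints in one set $D_k$; in particular $x\notin\Omega$. Assign to each point of the segment $[x,b]$ the index of the set $D_k$ that contains it, or that contains the endpoints of its interval $D$. This index is locally constant, hence constant. So $x\in D_j$, a contradiction.
\end{proof}

For $k\neq j$ we now have $A_j=W>A_k$ on $D_j$. This proves (1) of Theorem \ref{Tmain}, for every $f$. It also shows that the line $\{A_j=A_k\}$ strictly separates the convex hulls of $D_j$ and $D_k$. The cells have disjoint interiors, and $\Gamma\subset\overline\Omega$ because $\inter D_j\subset\inter C_j$.

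\section{The skeleton and proof of the main result}\label{s5}

In this section we assume that $\Omega$ contains no disc of radius greater than $R$, and that $u$ and $\nabla u$ are bounded. Then $D^2W$ is bounded.

We recall the following consequence of Serrin's moving plane method \cite{serrin}; see \cite[Section 4]{RS}. \emph{If $\Omega$ is unbounded, $\Pi$ is an open half-plane and $P$ is a bounded component of $\Omega\cap\Pi$, then the mirror image of $P$ in $\partial\Pi$ is contained in $\Omega$.} It implies the height estimate of \cite[Lemma 6.1]{RS}, whose short proof we include.

\begin{lemma}\label{Lheight}
Every point of such a component $P$ is at distance at most $3R$ from $\partial\Pi$.
\end{lemma}

\begin{proof}
Let $\Pi=\{x_2>0\}$, and suppose that $p\in P$ has height $t>3R$. Reflecting in horizontal lines, we see that $\{x_1\}\times[-x_2,x_2]\subset\Omega$ whenever $(x_1,x_2)\in P$.

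Fix $\lambda\in(R,t-2R)$. Let $P'$ be the component of $P\cap\{x_2>\lambda\}$ containing $p$, and let $(\alpha,\beta)$ be its projection on the $x_1$-axis. Then $(\alpha,\beta)\times[-\lambda,\lambda]\subset\Omega$, so $\beta-\alpha\le2R$. Also, $\partial P'\cap\Omega$ lies in the segment $\Sigma=[\alpha,\beta]\times\{\lambda\}$.

Let $z$ be at distance less than $t-\lambda-R$ from the midpoint of $\Sigma$. Every point of $\Sigma$ is closer to $z$ than to $p$. So the bisector of $p$ and $z$ cuts off from $\Omega$ a component that contains $p$ and is contained in $P'$. Reflecting it, we get $z\in\Omega$. Thus $\Omega$ contains a disc of radius $t-\lambda-R>R$, which is impossible.
\end{proof}

\begin{proposition}\label{Pthick}
If $x\in\Omega$ and the disc $B_r(x)$ is contained in $C_j$, then $r\le5R$.
\end{proposition}

\begin{proof}
Suppose $r>5R$. Every disc of radius greater than $R$ contained in $B_r(x)$ meets $\R^2\setminus\Omega$, and by (1) it meets $D_j$. Hence the convex hull of $D_j$ contains $B_{r-2R}(x)$. We can therefore find a compact connected set $\gamma\subset D_j$ whose convex hull $Q$ contains a disc centred at $x$ of radius greater than $3R$.

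Take a path in $\Omega$ from $x$ to a point outside $Q$, and let $p$ be its first point on $\partial Q$. The extreme points of $Q$ belong to $\gamma$. So $p$ is interior to a maximal segment $\Sigma\subset\partial Q$, whose endpoints lie in $\gamma$. Let $\Pi$ be the open half-plane that contains $x$ and is bounded by the line of $\Sigma$.

We claim that the component of $\Omega\cap\Pi$ containing $x$ lies in $Q$. Otherwise a second path in $\Omega$ from $x$ first reaches $\partial Q$ at a point $p'\notin\Sigma$. The two paths yield a simple arc in $Q\setminus\gamma$ from $p$ to $p'$, which separates the endpoints of $\Sigma$ in $Q$. This contradicts the connectedness of $\gamma$.

So that component is bounded. As $\dist(x,\partial\Pi)>3R$, this contradicts Lemma \ref{Lheight}.
\end{proof}

Proposition \ref{Pthick} leaves open the possibility that a cell has a long thin part running inside $\Omega$. The next result shows that such a part cannot be infinite.

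\begin{proposition}\label{Pspike}
If $C_j$ contains a half-line of direction $e_1$, then $D_j$ is not contained in any half-strip $\{x_1\le M,\ |x_2|\le M\}$.
\end{proposition}

\begin{proof}
Suppose that it is. After a translation, and with a larger $M$, the origin is the last point of $D_j$ on the $x_1$-axis. Since $C_j$ is closed and convex, the half-line $\ell=\{(t,0):t>0\}$ lies in $C_j$. By (1) it lies in $\Omega$.

Let $p_n=(n,0)$, and let $D_k$ be a component at distance at most $R$ from $p_n$. We have $A_j(p_n)\ge A_k(p_n)$, and $D^2W$ is bounded. Hence, by \eqref{taylor},
\begin{equation}\label{bounded}
\int_0^n(n-t)\,\tau_{e_2}(t,0)\,dt=W(p_n)-A_j(p_n)\le W(p_n)-A_k(p_n)\le C,
\end{equation}
with $C$ independent of $n$.

After a reflection we may assume $\partial_2u(1,0)\le0$. Let $\Omega^+$ be the component of $\Omega\cap\{x_2>0\}$ adjacent to $\ell$, and put
\[
\mu(x)=\min_{|s|\le x_2}u(x_1,s).
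\]
Suppose that $u>\mu$ on a closed disc $K\subset\Omega^+$. Construct $B\subset\Omega^+$ and $\psi$ as in \eqref{psi}, with $y_0=(1,0)$ and with $\e$ so small that $\psi<u$ in $\overline B$ and $u-\psi>\mu$ on $K$.

Now use polar coordinates centred at $p_n$, with $H$ the half-line from $p_n$ through the origin and $0<\theta<\pi$ in the upper half-plane. As $n\to\infty$, the corresponding running minima of $u$ converge to $\mu$ uniformly on $K$. So the same $\psi$ is admissible for all large $n$. The function $q$ of Proposition \ref{Pgap} does not depend on $n$ and is positive near $(1,0)$. Therefore the left-hand side of \eqref{bounded} is at least $\int_0^n(n-t)\,q(t,0)\,dt$, which tends to infinity. This is a contradiction.

Hence $u\equiv\mu$ in $\Omega^+$. As in \eqref{subgraph},
\[
\Omega^+=\{x_1>0,\ 0<x_2<\Theta(x_1)\}
\]
with $\Theta:(0,\infty)\to(0,\infty]$ lower semicontinuous. Set $\Theta(0)=0$, and consider the connected set $Z$ of \eqref{Z} over $[0,M+1]$. Its points of finite height lie in $\R^2\setminus\Omega$. The set $D_j$ is open and closed in $\R^2\setminus\Omega$ and has bounded height, so $Z\cap D_j$ is open and closed in $Z$. It contains the origin, and therefore $Z\subset D_j$. This is impossible, since $Z$ has a point with $x_1=M+1$.
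\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Tf}]
Let $x\in\Omega\setminus\Gamma$. Then $x\in\inter C_j$ for some $j$, and $\partial C_j\subset\Gamma$. So (2) follows from Proposition \ref{Pthick}, which also shows that no cell is the whole plane. An unbounded cell contains a half-line, so (3) follows from (1) and Proposition \ref{Pspike}.

To prove (4), we first check that $\sup_jA_j$ is locally the maximum of finitely many of the $A_j$. This is clear if $\partial\Omega$ has finitely many components.

Let $u$ be doubly periodic. The sets $D_j$ fall into finitely many classes modulo the lattice. They are bounded: otherwise one of them would contain a periodic curve, and this curve would disconnect $\Omega$. By (3), all the cells are bounded. We can write
\[
\nabla W(x)=Q_0x+\mbox{a periodic map},
\]
with $Q_0$ a constant symmetric matrix, and $Q_0\ge0$ by \eqref{support}. Suppose $Q_0e=0$ for a unit vector $e$. Then $e\cdot\nabla A_j$ takes finitely many values. A cell for which the value is largest contains a half-line of direction $e$, which is impossible. Hence $Q_0$ is positive definite. It follows that $W-A_j\to+\infty$ locally uniformly as $D_j$ tends to infinity, and the claim holds in this case too.

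In both cases the cells form a locally finite tiling of the plane by convex polygons, possibly unbounded. Since $A_j>A_k$ on $D_j$ for $k\ne j$, we have $D_j\subset\inter C_j$. Thus $\Gamma=\bigcup_j\partial C_j\subset\Omega$.

The vector $\nabla A_k-\nabla A_j$ is nonzero, is normal to the edge between $C_j$ and $C_k$, and points into $C_k$. Around a vertex these jumps add up to zero. Rotating them by a right angle gives the balancing condition.

No cell is a strip. Indeed, by Proposition \ref{Pspike} the set $D_j$ would be unbounded in both directions of the strip. It would then separate the two sides of the strip, which both lie in the connected set $\Omega$.

Consequently each $\partial C_j$ is connected. By (3), the disjoint curves $\partial C_j$ and $\partial D_j$ are either both closed or both properly embedded lines. By the Schoenflies theorem, $C_j\cap\Omega=C_j\setminus D_j$ is homeomorphic to $\partial C_j\times[0,1)$, so it deformation retracts onto $\partial C_j$. These retractions fit together into a deformation retraction of $\Omega$ onto $\Gamma$. In particular $\Gamma$ is connected.
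\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
By \cite[Section 2]{EK}, after rescaling, every planar Serrin domain satisfies $\dist(x,\partial\Omega)\le2c$ and $|\nabla u(x)|\le c$ for all $x\in\Omega$. Hence $u\le2c^2$, and Theorem \ref{Tf} applies with $R\le2c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and partial differential equations, Dekker, New York, 1990, 567--619.

\bibitem{BMMS} G. Bouchitt\'e, O. Mattei, G. W. Milton and P. Seppecher, \emph{On the forces that cable webs under tension can support and how to design cable webs to channel stresses}, Proc. R. Soc. A 475 (2019).

\bibitem{Br} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. 172 (1995), 25--48.

\bibitem{CFM} A. Cerezo, I. Fern\'andez and P. Mira, \emph{On the classification of Serrin planar domains}, arXiv:2601.09649.

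\bibitem{EK} M. Eichmair and T. Koerber, \emph{Weakly stable solutions of Serrin's problem}, arXiv:2608.19986.

\bibitem{FMW} M. M. Fall, I. A. Minlend and T. Weth, \emph{Unbounded periodic solutions to Serrin's overdetermined boundary value problem}, Arch. Ration. Mech. Anal. 223 (2017), 737--759.

\bibitem{HM} L. Hauswirth and P. Mira, \emph{All Serrin bands are unduloidal}, arXiv:2610.20581.

\bibitem{Ka} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990), 239--330.

\bibitem{KK} N. Korevaar and R. Kusner, \emph{The global structure of constant mean curvature surfaces}, Invent. Math. 114 (1993), 311--332.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989), 465--503.

\bibitem{LY} Q. Li and H. Yang, \emph{Rigidity of stationary domains for Robin torsion in the plane}, arXiv:2611.21050.

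\bibitem{PRS} F. Pacella, D. Ruiz and P. Sicbaldi, \emph{Nontrivial solutions to the relative overdetermined torsion problem in a cylinder}, arXiv preprint, 2024.

\bibitem{PR} M. Passare and H. Rullg{\aa}rd, \emph{Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

\bibitem{RS} A. Ros and P. Sicbaldi, \emph{Geometry and topology of some overdetermined elliptic problems}, J. Differential Equations 255 (2013), 951--977.

\bibitem{RSW} D. Ruiz, P. Sicbaldi and J. Wu, \emph{Modica type estimates and curvature results for overdetermined elliptic problems}, arXiv:2306.03658.

\bibitem{serrin} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Ration. Mech. Anal. 43 (1971), 304--318.

\bibitem{Sm} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, arXiv:1401.4847.

\bibitem{T} M. Traizet, \emph{Classification of the solutions to an overdetermined elliptic problem in the plane}, Geom. Funct. Anal. 24 (2014), 690--720.

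\end{thebibliography}

\end{document}
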